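\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\textbf{Spreading shapes and homogenization\\ of propagating terraces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study reaction-diffusion equations in a periodic medium of any dimension, with an arbitrary $C^1$ reaction term. We only assume that a positive periodic state invades $0$ from some compactly supported datum. We prove that every such invasion has an asymptotic shape: space splits into finitely many regions, growing linearly in time, in each of which the solution approaches a periodic stationary state. More generally, the equation homogenizes in the hyperbolic scaling to a well-posed system of interacting interfaces, which is determined by planar speeds alone. The stationary states may be degenerate, infinitely many and unordered. When the selected states are ordered, the shapes are convex and are given by a recursive Freidlin--G\"artner formula. This solves an open problem of Giletti and Rossi. Examples show that the usual Freidlin--G\"artner formula fails for terraces, and that the invaded region need not be convex.
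\end{abstract}

\section{Introduction}\label{sec:intro}

This paper deals with the equation
\begin{equation}\tag{$E$}\label{E}
\partial_t u=\operatorname{div}(A(x)\nabla u)+f(x,u),\qquad x\in\R^N,\quad N\ge1 .
\end{equation}
The matrix field $A\in C^2$ is symmetric and positive definite, $f\in C^1(\R^N\times\R)$, and both are $\Z^N$-periodic in $x$. We suppose that $f(x,0)\equiv0$ and that \eqref{E} has a positive periodic stationary solution $p$. All solutions and initial data are understood to lie between $0$ and $p$. A periodic stationary solution will be called a \emph{state}. By the strong maximum principle, a state other than $0$ is positive.

Our goal is to describe the invasion of $0$ by $p$ when nothing is known about the states in between. In dimension one, Ducrot, Giletti and Matano~\cite{DGM} and Giletti and Matano~\cite{GM}, extending the work of Fife and McLeod~\cite{FM}, showed that the transition is made by a \emph{propagating terrace}. This is a finite stack of pulsating fronts with ordered speeds, separated by states called platforms. Their method is based on intersection numbers and allows very degenerate nonlinearities.

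In higher dimension the basic question is the shape of the invaded region. When there is a single front, with (minimal) speed $c(e)$ in the direction $e$, this region grows like $t\,\mathcal W(c)$, where
\begin{equation}\label{wulff}
\mathcal W(c):=\{x\in\R^N:\ x\cdot e\le c(e)\ \text{ for all } e\in\mathbb S^{N-1}\}.
\end{equation}
This formula is due to Freidlin and G\"artner~\cite{FG} in the KPP case. It was extended by Weinberger~\cite{W} to monostable equations and by Rossi~\cite{R} to combustion and bistable ones. Homogeneous multistable equations, whose shapes are balls, are treated in~\cite{DM,R}.

For periodic multistable equations with nondegenerate states, Giletti and Rossi~\cite{GR1} constructed a terrace in each direction, and found that its platforms may change with the direction. In~\cite{GR2} they proved that each level spreads according to \eqref{wulff}, applied to the corresponding terrace speed, in two situations: when all the terraces have the same platforms, and when the stable states are ordered and certain shapes are of class $C^1$. They left the general case as an open problem. We solve it here, and we also remove the nondegeneracy assumption.

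\subsection{Terrace flows: some definitions}

A state $q\neq0$ is \emph{attracting from below} if, for small $\delta>0$, the solution with initial datum $q-\delta$ converges uniformly to $q$. A finite set $\cP$ of states is \emph{admissible} if it contains $0$ and $p$ and its nonzero elements are attracting from below. It carries the pointwise order, which need not be total. Given $\cP$, we fix $\delta>0$ such that, for each $q\in\cP\setminus\{0\}$, the function $q-\delta$ is positive and is attracted by $q$.

\begin{definition}\label{def:speed}
Let $a,b\in\cP$ with $b\not\le a$, let $e\in\mathbb S^{N-1}$, and let $w$ be the solution with initial datum $\max\{a,(b-\delta)\mathbf 1_{\{x\cdot e\le0\}}\}$. The \textbf{planar speed} of $b$ into $a$ is
$$c_{b,a}(e):=\sup\Big\{c\in\R:\ \liminf_{t\to+\infty}\ \inf_{x\cdot e\le ct}\big(w(t,x)-b(x)\big)\ge0\Big\}.$$
We set $H_{b,a}(\xi):=|\xi|\,c_{b,a}(\xi/|\xi|)$ for $\xi\ne0$, and $H_{b,a}(0):=0$.
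\end{definition}

These speeds are finite and do not depend on $\delta$ (Section~\ref{sec:barriers}). In the nondegenerate setting of~\cite{GR2}, if $b>a$ and the terrace from $b$ to $a$ has nonzero speeds, then $c_{b,a}(e)$ is the speed of its uppermost front. We will not need the existence of any front.

The next object describes a terrace whose steps are curved and may merge, split or cross.

\begin{definition}\label{def:flow}
Let $F\subset\R^N$ be compact and nonempty. A \textbf{terrace flow} issued from $F$ is a map $Q:[0,+\infty)\times\R^N\to\cP$ with the following three properties.
\begin{enumerate}
\item[$(T0)$] There are Lipschitz functions $\tau_q$ on $\R^N$, the \textbf{arrival times}, such that
$$Q(t,x)\ge q\iff t\ge\tau_q(x)\qquad(q\in\cP).$$
Moreover $\tau_0\equiv0$, and $C^{-1}\dist(\cdot,F)\le\tau_q\le C\dist(\cdot,F)$ for $q\neq0$ and some $C>0$.
\item[$(T1)$] If $\varphi\in C^1$, $\tau_b-\varphi$ has a local maximum at $x_0$, and $\tau_a(x_0)<\tau_b(x_0)$, then
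$$H_{b,a}(\nabla\varphi(x_0))\le1 .$$
\item[$(T2)$] For $a\neq p$ let $\tau^a:=\min\{\tau_q:\ q\not\le a\}$. If $\varphi\in C^1$ and $\tau^a-\varphi$ has a local minimum at $x_0\notin F$, then
$$H_{b,a}(\nabla\varphi(x_0))\ge1,\qquad\text{where } b:=Q(\tau^a(x_0),x_0).$$
\end{enumerate}
\end{definition}

By $(T0)$, $Q$ is nondecreasing in time, and its left limit $Q(t-,x)$ at $t>0$ is the largest $q$ with $\tau_q(x)<t$. Also, $Q(t,x)\le a$ if and only if $t<\tau^a(x)$. Condition $(T1)$ says that $b$ advances at least at its planar speed into any state which is already present. Condition $(T2)$ says that the region $\{Q\le a\}$ recedes at most at the planar speed of the state which replaces it. When $\cP=\{0,p\}$, they reduce to the eikonal equation $H_{p,0}(\nabla\tau_p)=1$ in the viscosity sense.

\subsection{The invasion assumption}

A solution is \emph{invading} if its initial datum is compactly supported and it converges locally uniformly to $p$ as $t\to+\infty$. The following hypothesis is in force throughout the paper.

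\begin{assumption}\label{ass}
Equation \eqref{E} has an invading solution.
\end{assumption}

This is the $N$-dimensional form of the main hypothesis of~\cite{DGM}. It allows continua of states, degenerate states and intersecting states. The state $0$ may be stable or unstable.

\subsection{Main results}

Our first result is that the dynamics selects finitely many states, each with a spreading shape.

\begin{theorem}[Existence of spreading shapes]\label{th:shape}
There exist an admissible set $\cP$ and compact sets $\Sigma_q=\{\tau_q\le1\}$, $q\in\cP\setminus\{0\}$, where $\tau_q$ is Lipschitz, positively homogeneous of degree one and positive outside the origin, with the following properties. Set $\Sigma_0=\R^N$. For each $y\in\R^N$, the set $\{q\in\cP:\ y\in\Sigma_q\}$ has a largest element $q_y$. Every invading solution $u$ satisfies, for every $\eta>0$,
$$\lim_{t\to+\infty}\ \sup\Big\{|u(t,ty)-q_y(ty)|:\ \dist\Big(y,\bigcup_{q\ne0}\partial\Sigma_q\Big)\ge\eta\Big\}=0 .$$
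\end{theorem}

In particular the level $q$ spreads in the direction $e$ with the exact speed $1/\tau_q(e)$, whatever the invading solution. The shapes are identified by the next theorem, which also covers large initial supports. The set $\cP$ is the same as above.

\begin{theorem}[Homogenization]\label{th:hom}
From each nonempty compact set $F$ there issues a unique terrace flow $Q_F$.
\begin{enumerate}[$(i)$]
\item The functions $\tau_q$ of Theorem~\ref{th:shape} are the arrival times of $Q_{\{0\}}$.
\item Let $\Omega\ne\emptyset$ be open and bounded, let $F=\overline\Omega$, and let $u_\eps$ be the solution with initial datum $p\,\mathbf 1_{\Omega/\eps}$. Then
\begin{equation}\label{conv}
u_\eps(t/\eps,x/\eps)-Q_F(t,x)(x/\eps)\to0\quad\text{as }\eps\to0,
\end{equation}
locally uniformly in $(0,+\infty)\times\R^N$ outside the graphs of the arrival times.
\end{enumerate}
\end{theorem}

Thus no additional law is needed at the junctions where several interfaces meet. Unbounded sets $\Omega$ reduce to bounded ones by the estimate \eqref{gauss} below. Hyperbolic limits and spreading from general supports have been studied for a single interface: see~\cite{MS} for KPP reactions, \cite{BS} for bistable ones under assumptions on their fronts, \cite{AG} for monostable ones and convex supports, \cite{LZ} for ignition in random media, and~\cite{GHR} for unbounded supports in periodic media.

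\begin{remark}\label{rk:P}
The theorems remain true if $\cP$ is replaced by a larger admissible set. If $0$ and $p$ are linearly stable and every state is linearly stable or linearly unstable, as in~\cite{GR2}, one may take for $\cP$ the finite set of all linearly stable states.
\end{remark}

When the states are ordered, the limit system can be solved explicitly.

\begin{theorem}[Recursive Freidlin--G\"artner formula]\label{th:formula}
Suppose that $\cP$ is totally ordered, $p=p_0>p_1>\dots>p_M=0$. Then the spreading shapes are convex, and for $0\le k<M$,
\begin{equation}\label{formula}
\Sigma_{p_k}=\mathcal W\big(\max\{c_{p_k,0},\,S_{k-1}\}\big),
\end{equation}
where $S_{-1}:=0$ and $S_k(e):=\max\{x\cdot e:\ x\in\Sigma_{p_k}\}$.
\end{theorem}

In words, a level either advances by its own means or is pushed by the level above it. The push comes from the actual shape of the upper level, which lags behind the planar fronts at a corner. Our last theorem shows that this correction is needed, and that convexity can be lost when the states are not ordered.

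\begin{theorem}[Failure of the classical formula]\label{th:ex}\
\begin{enumerate}[$(i)$]
\item For $N=2$, there is an equation satisfying Assumption~\ref{ass} with exactly three linearly stable states $0<1<2=p$, all other states being linearly unstable, for which
$$\Sigma_1\subsetneq\mathcal W(\bar c).$$
Here $\bar c(e)$ is the speed of the lowest step of the planar terrace, that is, the supremum of the $c$ such that the solution $w$ with datum $2\cdot\mathbf 1_{\{x\cdot e\le0\}}$ satisfies $\liminf_{t\to+\infty}\inf_{x\cdot e\le ct}w\ge1$.
\item For $N=3$, there is an equation satisfying Assumption~\ref{ass}, with $0$ and $p$ linearly stable, whose invaded set $\bigcup_{q\neq0}\Sigma_q$ is not convex.
\end{enumerate}
\end{theorem}

By $(i)$, the formula of~\cite{GR2} does not survive the removal of the additional hypotheses made there. Our results concern the positions of the interfaces at order $t$; we do not study profiles or lower order corrections. The absence of a drift term in \eqref{E} is used in the proofs.

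\paragraph{Plan of the paper} Section~\ref{sec:prelim} introduces a family of monotone solutions and a decay lemma in cones. In Section~\ref{sec:platforms} we show that these solutions select finitely many states, and we characterize planar speeds by ancient solutions. Section~\ref{sec:unique} contains the comparison principle for terrace flows. Theorems~\ref{th:shape} and~\ref{th:hom} are proved in Section~\ref{sec:hom}; the main step is the verification of $(T2)$. Theorem~\ref{th:formula} is proved in Section~\ref{sec:formula}, and Section~\ref{sec:ex} presents the examples.

\section{Monotone solutions and fundamental lemma}\label{sec:prelim}

We write $\cL=\operatorname{div}(A\nabla\,\cdot)$ and $Y=[0,1]^N$, and we denote by $\lfloor x\rfloor\in\Z^N$ the componentwise integer part of $x$. By parabolic estimates, families of solutions are relatively compact in $C^{1,2}_{loc}$ away from their initial time. Linear equations with merely continuous potentials are understood in the strong Sobolev sense.

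The heat kernel of $\cL$ has two-sided Gaussian bounds~\cite{Ar}. The upper bound gives, for each $\kappa>0$, a constant $C_\kappa$ such that any two solutions satisfy, for $m\ge0$, $y\in\R^N$ and $t>0$,
\begin{equation}\label{gauss}
(u_1-u_2)(0,\cdot)\le m\,e^{\kappa|\cdot-y|}\quad\Longrightarrow\quad(u_1-u_2)(t,y)\le C_\kappa\,m\,e^{C_\kappa t}.
\end{equation}
In particular, if $u(0,\cdot)$ vanishes outside a set $U$, then
\begin{equation}\label{finite}
u(t,y)\le Ce^{C_1t-\dist(y,U)}.
\end{equation}

\begin{lemma}\label{lem:theta}
There is a continuous, compactly supported, stationary weak subsolution $\theta$, with $0\le\theta<p$, from which the solution is invading.
\end{lemma}

\begin{proof}
Let $u$ be invading. By the Gaussian bounds, there are $S,R_1>0$ such that the solution with datum $\frac p2\mathbf 1_{B_1}$ exceeds $u(1,\cdot)$ outside $B_{R_1}$ at time $S$. Let $\theta_0<p$ be continuous, compactly supported and close to $p$ on a large ball. Since $u(1,\cdot)<p$, the solution issued from $\theta_0$ exceeds $u(1,\cdot)$ everywhere at time $S$. It is therefore invading, and it lies strictly above $\theta_0$ at all times $T\ge T_0$, for some $T_0>0$.

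For $R$ large, the solution $u_R$ of the Dirichlet problem in $B_R$ with datum $\theta_0$ then satisfies $u_R(T,\cdot)\ge\theta_0$ for $T\in[T_0,2T_0]$. By iteration, $u_R(t+T,\cdot)\ge u_R(t,\cdot)$ for all $t\ge0$ and $T\ge T_0$. Hence $u_R$ converges as $t\to+\infty$ to $\theta:=\sup_tu_R\ge\theta_0$, which is a stationary solution of the Dirichlet problem. We have $\theta<p$ by the strong maximum principle, and we extend $\theta$ by zero.
\end{proof}

For a finite nonempty set $\Lambda\subset\Z^N$, let $v_\Lambda$ be the solution with datum $\max_{h\in\Lambda}\theta(\cdot-h)$. It is nondecreasing in time. At some time, $v_{\{0\}}$ exceeds the translates of $\theta$ by the $2N$ unit lattice vectors. By comparison and iteration, there is $\gamma>0$, independent of $\Lambda$, such that
\begin{equation}\label{mono}
v_\Lambda(t+s,x+h)\ge v_\Lambda(t,x)\qquad\text{for } t\ge0,\ h\in\Z^N,\ s\ge|h|/\gamma .
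\end{equation}
It follows that, uniformly in $\Lambda$,
\begin{equation}\label{inv}
v_\Lambda(t,x)-p(x)\to0\qquad\text{as } t-\dist(x,\Lambda)/\gamma\to+\infty .
\end{equation}

We now linearize at a state $q$. For $\xi\in\R^N$, let $k_q(\xi)$ be the periodic principal eigenvalue for which the equation $\partial_tZ=\cL Z+\partial_uf(x,q)Z$ has a solution $e^{k_q(\xi)t-\xi\cdot x}\phi_\xi(x)$, with $\phi_\xi$ periodic and $\min\phi_\xi=1$. We have
\begin{equation}\label{eigen}
k_q(0)\le k_q(\xi)\le k_q(0)+\|A\|_\infty|\xi|^2 .
\end{equation}
The first inequality holds because $k_q$ is convex and, $\cL$ being self-adjoint, even. For the second, multiply the equation of $\phi_\xi$ by $\phi_\xi$ and integrate over $Y$: the first order terms cancel, and Rayleigh's formula applies. If $q$ is attracting from below, then $k_q(0)\le0$, since otherwise $q-s\phi_0$ would be a supersolution for small $s>0$. Set
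$$K_q:=\{0\}\ \text{ if } k_q(0)\le0,\qquad K_q:=\{w:\ w\cdot\xi\le k_q(\xi)\text{ for all }\xi\}\ \text{ if } k_q(0)>0 .$$

If $k_0(0)>0$, then $K_0$ is a compact convex neighbourhood of the origin. It is the spreading shape of all KPP equations with the same linearization at $0$ as \eqref{E}, see~\cite{FG,W,BHN}. There are KPP reactions below $f$ whose linearizations are arbitrarily close to that of $f$. Hence, in this case, every nontrivial solution $\zeta$ of \eqref{E} satisfies
\begin{equation}\label{kpp}
\liminf_{t\to+\infty}\ \min_{x\in tK'}\zeta(t,x)>0\qquad\text{for every compact }K'\subset\operatorname{int}K_0 .
\end{equation}

The next lemma turns a small error into an exponentially small one. Related estimates in shrinking domains appear in~\cite{GHR}.

\begin{lemma}[Decay in cones]\label{lem:cone}
Let $q$ be a state and let $K$ be a compact convex set with $K_q\subset\operatorname{int}K$. There are $\omega,C>0$ with the following property. Let $0<T'\le T$, $y\in\R^N$ and
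$$D=\{(t,x):\ 0\le t\le T',\ x-y\in(t-T)K\}.$$
Let $Z:D\to[0,1]$ be continuous, vanish at $t=0$, and be a classical solution of
\begin{equation}\label{lin}
\partial_tZ\le\cL Z+(\partial_uf(x,q)+\omega)Z\quad\text{where }Z>0 .
\end{equation}
Then $Z(t,x)\le Ce^{2\omega(t-T)+C|x-y|}$ in $D$. For fixed $K$, the same $\omega$ serves for all states with $k_q(0)\le0$.
\end{lemma}

\begin{proof}
Let $\bar k(\xi)=\|A\|_\infty|\xi|^2$ if $k_q(0)\le0$, and $\bar k=k_q$ otherwise. By \eqref{eigen}, $\bar k\ge\max\{k_q,0\}$. For each $w\in\partial K$ there is $\xi$ with $w\cdot\xi>\bar k(\xi)$. By compactness there are $\omega>0$ and finitely many $\xi_j$ such that $\max_j(w\cdot\xi_j-\bar k(\xi_j))\ge2\omega$ on $\partial K$. The function
$$\sum_j e^{(\bar k(\xi_j)+2\omega)(t-T)-\xi_j\cdot(x-y)}\phi_{\xi_j}(x)$$
is a positive supersolution of the linear equation in \eqref{lin}, and it is at least $1$ on the lateral boundary of $D$. By the maximum principle it dominates $Z$.
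\end{proof}

\section{Platforms and planar speeds}\label{sec:platforms}

\subsection{Finiteness of the set of platforms}

We call \emph{platform} a state which is the limit, locally uniformly in $\R\times\R^N$, of a sequence $v_{\Lambda_n}(t_n+\cdot,h_n+\cdot)$ with $t_n\to+\infty$ and $h_n\in\Z^N$. Both $0$ and $p$ are platforms.

\begin{lemma}\label{lem:flat}
If $t_n\to+\infty$ and $\partial_tv_{\Lambda_n}(t_n,x_n)\to0$, then a subsequence of $v_{\Lambda_n}(t_n+\cdot,\lfloor x_n\rfloor+\cdot)$ converges to a platform.
\end{lemma}

\begin{proof}
The time derivative of a limit is a nonnegative solution of a linear equation, and it vanishes at some point. By the strong maximum principle and forward uniqueness, the limit is stationary. By \eqref{mono}, it lies below each of its integer translates, so it is periodic.
\end{proof}

In dimension one, the quadratic bound in \eqref{eigen} was used in~\cite{DGM,GM} to show that the state behind a moving front is isolated from below. The following proposition develops this idea.

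\begin{proposition}\label{prop:finite}
The set of platforms is admissible.
\end{proposition}

\begin{proof}
The state $p$ is attracting from below, because $p-s\ge\theta$ for small $s>0$. Let $q\notin\{0,p\}$ be a platform. Write $v_n=v_{\Lambda_n}(\cdot,h_n+\cdot)$, so that $v_n(t_n+\cdot,\cdot)\to q$. By \eqref{inv}, $t_n-\dist(h_n,\Lambda_n)/\gamma$ is bounded above. Thus, for large $n$,
\begin{equation}\label{base}
v_n(0,x)=0\quad\text{for }|x|\le\gamma t_n/2 .
\end{equation}

\emph{Step 1: $k_q(0)\le0$.} Suppose the contrary. Testing Rayleigh's quotient with a cut-off of $\phi_0$, we find a ball $B_R$ in which $\cL+\partial_uf(x,q)$ has a principal Dirichlet eigenvalue $2\mu>0$, with eigenfunction $\phi>0$. Choose $0<\sigma<\min q$ such that $|\partial_uf(x,s)-\partial_uf(x,q)|\le\mu$ when $|s-q(x)|\le\sigma$. By \eqref{base} there is a last time $s_n<t_n$ at which $\max_{\overline B_R}|v_n-q|=\sigma$, and $s_n\to+\infty$ by \eqref{finite}.

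As $\partial_tv_n\ge0$, Green's formula shows that $I_n(t)=\int_{B_R}\phi\,\partial_tv_n$ satisfies $I_n'\ge\mu I_n$ on $[s_n,t_n]$. Hence
$$\int_{B_R}\big(v_n(t_n,x)-v_n(s_n,x)\big)\phi(x)\,dx\le I_n(t_n)/\mu\to0 .$$
The functions $v_n(t_n,\cdot)-v_n(s_n,\cdot)$ are nonnegative and equicontinuous, so they tend to $0$ uniformly on $\overline B_R$. This contradicts the choice of $s_n$.

\emph{Step 2: finiteness.} Let $\omega$ be given by Lemma~\ref{lem:cone} for $K=\overline B_{\gamma/2}$. Choose $\sigma\in(0,1/2)$ such that
\begin{equation}\label{modulus}
|\partial_uf(x,s)-\partial_uf(x,s')|\le\omega\quad\text{for } s,s'\in[0,\max p],\ |s-s'|\le\sigma .
\end{equation}
Neither number depends on $q$. Let $\psi$ be any solution defined for $t\le0$ with $|\psi-q|\le\sigma$. On the cone $\{0\le t\le t_n,\ |x|\le\gamma(t_n-t)/2\}$, \eqref{mono} gives, for large $n$,
$$v_n(t,x)\le v_n\big(t_n+\sqrt N/\gamma,\,x-\lfloor x\rfloor\big)\le q(x)+\sigma .$$
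Therefore, where $Z=(v_n-\psi(\cdot-t_n,\cdot))_+$ is positive, both functions are within $\sigma$ of $q$, and \eqref{lin} holds. Also $Z=0$ at $t=0$ by \eqref{base}. We apply Lemma~\ref{lem:cone} and let $n\to\infty$:
\begin{equation}\label{ancient}
q(x)-\psi(t,x)\le Ce^{2\omega t}\qquad\text{for }x\in Y,\ t\le-2\sqrt N/\gamma .
\end{equation}
If $q'\notin\{0,p\}$ is a platform with $|q-q'|\le\sigma$, the choice $\psi=q'$ gives $q\le q'$, and $q=q'$ by symmetry. Since the set of states is compact in the uniform norm, there are finitely many platforms.

\emph{Step 3: attraction.} Let $\sigma'=\min\{\sigma,\min q\}$. Suppose that $\psi$ is defined for $t\le0$, is periodic in $x$, and satisfies $q-\sigma'\le\psi\le q$. By Step~1, $I(t)=\int_Y(q-\psi)\phi_0$ satisfies $I'\le\omega I$. By \eqref{ancient}, $I(0)\le e^{-\omega t}I(t)\le Ce^{\omega t}\to0$ as $t\to-\infty$. Thus $\psi(0,\cdot)=q$.

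Let $\psi_s$ be the solution with datum $q-s$, where $0<s<\sigma'$. If, along a sequence $s\to0$, the norm $\|q-\psi_s(t,\cdot)\|_\infty$ reached $\sigma'$ at a first time $T_s$, then $T_s\to+\infty$, and a limit of $\psi_s(T_s+\cdot,\cdot)$ would contradict the previous paragraph. So some $\psi_s$ stays above $q-\sigma'$. By the previous paragraph again, all its limit points as $t\to+\infty$ equal $q$.
\end{proof}

From now on, $\cP$ is any admissible set which contains the platforms. This accounts for Remark~\ref{rk:P}.

\subsection{Planar speeds and ancient solutions}\label{sec:barriers}

Let $q\in\cP\setminus\{0\}$. Comparing with the solution issued from $q-\delta$ by means of \eqref{gauss}, we find for each $\sigma>0$ numbers $T,R>0$ such that every solution satisfies
\begin{equation}\label{attr}
u(t,\cdot)\ge q-\delta\ \text{ on }B_R(x)\quad\Longrightarrow\quad u(t+T,x)\ge q(x)-\sigma .
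\end{equation}
In particular, an ancient solution which is everywhere at least $q-\delta$ is at least $q$. It also follows from \eqref{attr} that the planar speeds do not depend on $\delta$.

\begin{lemma}\label{lem:barrier}
Let $a,b\in\cP$ with $b\not\le a$, and let $e\in\mathbb S^{N-1}$. The speed $c_{b,a}(e)$ is finite. Consider solutions $W$, defined for $t\le0$, such that for some constant $C$,
\begin{equation}\label{barrier}
W\ge a\ \text{ everywhere},\qquad W\ge b-\delta\ \text{ on }\{x\cdot e\le ct-C\}.
\end{equation}
\begin{enumerate}[$(i)$]
\item If $c<c_{b,a}(e)$, every such solution satisfies $W\ge b$.
\item If $c>c_{b,a}(e)$, there is one with $C=2+\sqrt N$ and $W(0,y_*)\le b(y_*)-\delta$ for some $y_*\in Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be as in Definition~\ref{def:speed}, and set
$$X(t)=\sup\{z:\ w(t,\cdot)\ge b-\delta\text{ on }\{x\cdot e\le z\}\}.$$
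We have $a\not\ge b-\delta$ by \eqref{attr}, so comparing $w$ with $a$ in \eqref{gauss} gives $X(t)\le C_1t+C$. Comparing $w$ with the solution issued from $b-\delta$ shows that $X$ is locally bounded below on some interval $[T_1,+\infty)$. By \eqref{attr}, $X(t+T)\ge X(t)-R$ for suitable $T$ and $R$, and $c_{b,a}(e)=\liminf_{t\to+\infty}X(t)/t$. This number is thus finite.

$(i)$ Fix $(t,x)$. For each $T>0$ there is $h\in\Z^N$ with $h\cdot e=-cT+O(1)$ such that $W(t-T,\cdot)\ge w(0,\cdot-h)$. Then $W(t,x)\ge w(T,x-h)$, and we let $T\to+\infty$.

$(ii)$ The function $X(t)-ct$ is not bounded below. Choose $t_n\in[T_1,n]$ at which it is within $1$ of its infimum over $[T_1,n]$. Then $t_n\to+\infty$, and $X(t_n+t)\ge X(t_n)+ct-1$ for $T_1-t_n\le t\le0$. There is $x_n$ with $x_n\cdot e\le X(t_n)+1$ and $w(t_n,x_n)<b(x_n)-\delta$. Any limit of $w(t_n+\cdot,\lfloor x_n\rfloor+\cdot)$ has the required properties.
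\end{proof}

As a consequence, for $b>a>a'$ in $\cP$,
\begin{equation}\label{chain}
c_{b,a'}(e)\ge\min\{c_{b,a}(e),\,c_{a,a'}(e)\}.
\end{equation}
Otherwise, take $c$ strictly between the two sides and $W$ given by $(ii)$ for the pair $(b,a')$. Two applications of $(i)$ give $W\ge a$ and then $W\ge b$, a contradiction.

\section{Uniqueness of terrace flows}\label{sec:unique}

We use the doubling of variables of Crandall and Lions~\cite{CL}, with the same penalization for all states. At a maximum point, the state ahead is read from one flow and the state behind from the other. Conditions $(T1)$ and $(T2)$ then involve the same planar speed in the same direction, so no continuity of the speeds is needed.

\begin{proposition}[Comparison]\label{prop:comp}
Let $Q$ be a terrace flow issued from $F$, with arrival times $\tau_q$. Let $Q'=\widetilde Q(\cdot+t_1,\cdot+x_1)$, with $t_1\ge0$, be a shift of any terrace flow $\widetilde Q$. Its arrival times are $\tau'_q=(\widetilde\tau_q(\cdot+x_1)-t_1)_+$.
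\begin{enumerate}[$(i)$]
\item If $\tau'_p=0$ on $F$, then $\tau'_q\le\tau_q$ for all $q$.
\item If $\cP$ is totally ordered and $\tau'_{\bar q}\le\tau_{\bar q}$ for some $\bar q\ne0$, then $\tau'_q\le\tau_q$ for all $q\le\bar q$.
\end{enumerate}
In particular, at most one terrace flow is issued from $F$.
\end{proposition}

\begin{proof}
The functions $\tau'_q$ satisfy $(T1)$. Set $\bar q=p$ in case $(i)$, and let $J=\{q\in\cP:\ 0\ne q\le\bar q\}$. In both cases $\tau'_q=0$ on $F$ for $q\in J$. Suppose that the conclusion fails. For $\eta>0$ small and $\Phi(s)=s+\eta(s+s^2)$, we have
$$m:=\sup_{q\in J,\ x\in\R^N}\big(\tau'_q(x)-\Phi(\tau_q(x))\big)>0 .$$
For $\alpha>0$, the growth conditions in $(T0)$ imply that
$$G(q,x,y)=\tau'_q(x)-\Phi(\tau_q(y))-|x-y|^2/\alpha$$
attains its maximum $\bar m\ge m$ over $J\times\R^N\times\R^N$, say at $(q,x,y)$. By the Lipschitz bound, $G(q',x',y')\le\tau'_{q'}(y')-\Phi(\tau_{q'}(y'))+C\alpha$ at every point. We fix $\alpha$ with $C\alpha<m$. Then $y\notin F$, and in case $(ii)$ no maximum point has $\bar q$ as its first component. Set
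$$t=\tau'_q(x)>0,\quad s=\tau_q(y)>0,\quad a=Q'(t-,x),\quad b=Q(s,y),\quad\xi=2(x-y)/\alpha .$$
We have $q\not\le a$ and $q\le b$, hence $b\not\le a$. Every $q'\not\le a$ satisfies $\tau'_{q'}(x)\ge t$. If moreover $q'\in J$, then
$$\Phi(\tau_{q'}(y'))\ge t-\bar m-|x-y'|^2/\alpha\qquad\text{for all }y'.$$
This extends to all $q'\not\le a$, because those outside $J$ lie above $\bar q$, and $\bar q\not\le a$. Equality holds for $q'=q$ and $y'=y$. Thus $\tau^a(y)=s$, and $\Phi^{-1}(t-\bar m-|x-\cdot|^2/\alpha)$ touches $\tau^a$ from below at $y$. By $(T2)$,
$$H_{b,a}(\xi)\ge\Phi'(s)>1 .$$

Next, $b\in J$. Otherwise we are in case $(ii)$ and $b>\bar q$. Then $\tau_{\bar q}(y)\le s$ and $\tau'_{\bar q}(x)\ge t$, so $(\bar q,x,y)$ is a maximum point, which was excluded. Since $\tau_b(y)\le s$ and $\tau'_b(x)\ge t$, the point $(b,x,y)$ is a maximum point of $G$. As $\tau'_a(x)<t\le\tau'_b(x)$, condition $(T1)$ gives $H_{b,a}(\xi)\le1$, a contradiction.
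\end{proof}

\section{Existence of and convergence to a terrace flow}\label{sec:hom}

Let $F$ be compact and nonempty. Take finite sets $\Lambda_\eps\subset\Z^N$ such that $\eps\Lambda_\eps\to F$ in the Hausdorff distance, and write $v_\eps=v_{\Lambda_\eps}$. We first treat these monotone solutions.

\begin{proposition}\label{prop:hom}
There exists a terrace flow $Q_F$ issued from $F$, and \eqref{conv} holds for $v_\eps$.
\end{proposition}

By Proposition~\ref{prop:comp}, it suffices to show that every sequence $\eps\to0$ has a subsequence along which \eqref{conv} holds for some terrace flow issued from $F$. This occupies the next three subsections.

\subsection{Arrival times and local limits}

As in the study of a single interface~\cite{LZ}, we introduce first passage times. For $q\in\cP\setminus\{0\}$ and $h\in\Z^N$, let
$$T^\eps_q(h)=\min\{t\ge0:\ v_\eps(t,\cdot)\ge q-\delta\text{ on }h+Y\}.$$
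By \eqref{mono}, $|T_q^\eps(h)-T_q^\eps(h')|\le|h-h'|/\gamma$. By \eqref{inv}, $T_q^\eps$ is bounded on $\Lambda_\eps$ uniformly in $\eps$. By \eqref{finite}, $C_1T_q^\eps(h)\ge\dist(h,\Lambda_\eps)-C$. Hence, along a subsequence, $\eps T_q^\eps(\lfloor x/\eps\rfloor)$ converges locally uniformly to a $\gamma^{-1}$-Lipschitz function $\tau_q$ which satisfies the bounds in $(T0)$. We set $\tau_0=0$. Clearly $\tau_q$ is nondecreasing in $q$.

A \emph{local limit} at $(t,x)$, where $t>0$, is a limit along a further subsequence of $v_\eps(t_\eps+\cdot,h_\eps+\cdot)$, with $h_\eps\in\Z^N$ and $(\eps t_\eps,\eps h_\eps)\to(t,x)$. It is an entire solution $v_\infty$. If $\tau_q(x)<t$, then $v_\infty\ge q-\delta$ everywhere, and so $v_\infty\ge q$.

Suppose that $[t,t+2r]$ contains none of the numbers $\tau_q(x)$, for some $r>0$. Since $v_\eps$ is bounded and nondecreasing in time, there are $s_\eps$ with $\eps s_\eps\in[t+r,t+2r]$ and $\partial_tv_\eps(s_\eps,h_\eps)\to0$. By Lemma~\ref{lem:flat}, $v_\eps(s_\eps+\cdot,h_\eps+\cdot)$ converges along a subsequence to some $q^*\in\cP$. Then $\tau_{q^*}(x)\le t+2r$, hence $\tau_{q^*}(x)<t$ and $v_\infty\ge q^*$. By monotonicity in time, $v_\infty\le q^*$. Thus $v_\infty=q^*$, and $q^*$ is the largest element of $\{q:\ \tau_q(x)<t\}$.

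Applying this at slightly later times, we see that $\{q:\ \tau_q(x)\le t\}$ has a largest element $Q(t,x)$ for all $t\ge0$. This defines a map $Q$ satisfying $(T0)$. By monotonicity in time again, every local limit at any $(t,x)$ satisfies
\begin{equation}\label{local}
Q(t-,x)\le v_\infty\le Q(t,x).
\end{equation}
This proves \eqref{conv}. It remains to check $(T1)$ and $(T2)$.

\subsection{Lower bound on the speeds: proof of $(T1)$}

The argument is a blow-up at a contact point, in the spirit of~\cite{R}. Let $a,b,\varphi,x_0$ be as in $(T1)$. We may assume that the maximum is strict and that $\xi=\nabla\varphi(x_0)\ne0$. Let $h_\eps$ maximize $\eps T_b^\eps(h)-\varphi(\eps h)$ among the $h$ such that $\eps h$ lies in a small closed ball around $x_0$. Then $\eps h_\eps\to x_0$ and, for each fixed $h$,
$$T_b^\eps(h_\eps+h)\le T_b^\eps(h_\eps)+\xi\cdot h+o(1).$$
Let $W$ be a local limit at $(\tau_b(x_0),x_0)$ associated with $h_\eps$ and $t_\eps=T^\eps_b(h_\eps)-1$. We have $W\ge a$, and $W(t,\cdot)\ge b-\delta$ on $h+Y$ whenever $t>\xi\cdot h+1$. So $W$ satisfies \eqref{barrier} with $e=\xi/|\xi|$ and $c=1/|\xi|$. But $W(0,\cdot)\le b-\delta$ somewhere in $Y$. By Lemma~\ref{lem:barrier}$(i)$, $c\ge c_{b,a}(e)$, which is $(T1)$.

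\subsection{Upper bound on the speeds: proof of $(T2)$}

Let $a,b,\varphi,x_0$ be as in $(T2)$. Set $t_0=\tau^a(x_0)>0$ and $\xi=\nabla\varphi(x_0)$, so that
\begin{equation}\label{touch}
\tau^a(x)\ge t_0+\xi\cdot(x-x_0)-o(|x-x_0|).
\end{equation}
Suppose that $H_{b,a}(\xi)<1$. Write $\xi=|\xi|e$, where the unit vector $e$ is arbitrary if $\xi=0$. Choose $c>\max\{c_{b,a}(e),0\}$ with $c|\xi|<1$, and let $W$ and $y_*$ be given by Lemma~\ref{lem:barrier}$(ii)$.

We will compare $v_\eps$ with a translate of $W$. The information at hand is only accurate up to $o(1)$, and such errors need not be damped, since $a$ and $b$ may be degenerate or unstable. We show that the error is in fact exponentially small shortly before the contact time. It then has no time to grow before a contradiction appears.

\medskip\noindent\emph{Step 1: choice of a cone.}

\begin{claim}\label{cl:K}
There are $\beta>0$ and a compact convex neighbourhood $K$ of $0$ such that
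\begin{equation}\label{back}
\tau^a(x_0-sw)>t_0-s\qquad\text{for }0<s\le t_0,\ w\in(1+\beta)K,
\end{equation}
and such that either $K_a\subset\operatorname{int}K$, or $a=0$ and $\inf W>0$.
\end{claim}

\begin{proof}
Since $\tau^a$ is $\gamma^{-1}$-Lipschitz, \eqref{back} holds for $K=\overline B_{\gamma/2}$ and $\beta=1/2$. This settles the case $k_a(0)\le0$. In the remaining case, $a=0$ and \eqref{kpp} is available. Let $\zeta$ be the solution with datum $m_0\mathbf 1_Y$, where $m_0=\min_{q\in\cP\setminus\{0\}}\min(q-\delta)>0$.

Suppose first that some $w\in\operatorname{int}K_0$ satisfies $w\cdot e>c$. Fix $(t,x)$ with $t\le0$. For $T$ large and $h=\lfloor x-Tw\rfloor$, \eqref{barrier} gives $W(t-T,\cdot)\ge m_0$ on $h+Y$. Hence $W(t,x)\ge\zeta(T,x-h)$. By \eqref{kpp}, $\inf W>0$, and the same $K$ will do.

Otherwise $w\cdot\xi\le c|\xi|<1$ on $K_0$. For $q\ne0$ we have $v_\eps(T^\eps_q(h)+t,x)\ge\zeta(t,x-h)$. By \eqref{kpp} and \eqref{local}, $Q(\tau_q(x)+s,x+sw)\neq0$ for $s>0$ and $w\in\operatorname{int}K_0$. By continuity,
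\begin{equation}\label{tau0}
\tau^0(x+sw)\le\tau^0(x)+s\qquad\text{for }s\ge0,\ w\in K_0 .
\end{equation}
By \eqref{touch}, there is $s_0\in(0,t_0)$ such that the inequality in \eqref{back} holds for $0<s\le s_0$ and all $w$ in a neighbourhood of $K_0$. For $s_0\le s\le t_0$ and $w\in K_0$, \eqref{tau0} gives
$$\tau^0(x_0-sw)\ge\tau^0(x_0-s_0w)-(s-s_0)>t_0-s .$$
By compactness, the strict inequality persists for $w$ near $K_0$. We take $K=(1+\beta)K_0$ with $\beta$ small.
\end{proof}

\noindent\emph{Step 2: the order of the interfaces in the cone.} Let $\eta\in(0,1)$ satisfy $c|\xi|(1+\eta)<1$; it will be fixed in Step~4. For $r>0$ set $t_1=t_0-\eta r$, $t_2=t_0+\eta^2r$ and
$$D=\{(t,x):\ 0\le t\le t_1,\ x-x_0\in(t-t_0-r)K\}.$$
If $r$ is small enough, depending on $\eta$, each $(t,x)\in D$ satisfies at least one of the following:
\begin{enumerate}
\item[(I)] $t<\tau^a(x)$;
\item[(II)] $t>0$, $\ Q(t,x)\le b$ \ and \ $(x-x_0)\cdot e<c(t-t_2)$.
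\end{enumerate}
Indeed, write $s=t_0-t\ge\eta r$ and $x=x_0-(s+r)w$ with $w\in K$. If $s\ge r/\beta$, then (I) follows from \eqref{back}. If $s<r/\beta$, then $(t,x)$ is within $O(r)$ of $(t_0,x_0)$. For small $r$ we thus have $t>0$ and, by continuity of the arrival times, $Q(t,x)\le b$. If (I) fails, then $\xi\cdot(x-x_0)\le-s+o(r)$ by \eqref{touch}. If (II) fails, then
$$\xi\cdot(x-x_0)\ge-c|\xi|(s+\eta^2r)\ge-c|\xi|(1+\eta)s .$$
As $s\ge\eta r$, these two inequalities are incompatible for small $r$. We fix such an $r$.

\medskip\noindent\emph{Step 3: an exponential estimate.} Let $h_\eps=\lfloor x_0/\eps\rfloor$ and $W_\eps(t,x)=W(t-t_2/\eps,x-h_\eps)$. Let $\mathcal S=\{a,b\}$ if $K_a\subset\operatorname{int}K$, and $\mathcal S=\{b\}$ otherwise. Since $K_b=\{0\}$, Lemma~\ref{lem:cone} applies with this $K$ to each $q\in\mathcal S$. Let $\omega$ be the smallest of the resulting rates. Choose $\sigma\in(0,1/2)$ satisfying \eqref{modulus} and $2\sigma<\|a-b\|_\infty$.

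\begin{claim}\label{cl:zones}
For small $\eps$, at each point $(t,x)\in D/\eps$ where $v_\eps>W_\eps$, there is $q\in\mathcal S$ such that $|W_\eps(t,x)-q(x)|<\sigma$ and $|v_\eps(t,\cdot)-q|<\sigma$ on $x+Y$.
\end{claim}

\begin{proof}
Take any sequence of such points $(t_\eps,x_\eps)$, with $(\eps t_\eps,\eps x_\eps)\to(t,x)\in D$ and $x_\eps-\lfloor x_\eps\rfloor\to y$. It is enough to obtain the conclusion along a subsequence.

If $t>0$, the translates of $v_\eps$ and $W_\eps$ by $(t_\eps,\lfloor x_\eps\rfloor)$ converge along a subsequence to entire solutions $v_\infty$ and $W_\infty$. In case (I), $v_\infty\le a\le W_\infty$ by \eqref{local}. In case (II), $W_\infty\ge b-\delta$ everywhere by \eqref{barrier}, so $v_\infty\le b\le W_\infty$. Thus $v_\infty\le q\le W_\infty$ for some $q\in\{a,b\}$, while $v_\infty(0,y)\ge W_\infty(0,y)$. Both values equal $q(y)$, and $v_\infty(0,\cdot)=q$ by the strong maximum principle.

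If $t=0$, then (I) holds and $x\notin F$. By \eqref{finite}, $v_\eps(t_\eps,x_\eps+\cdot)\to0$ locally uniformly. Since $a\le W_\eps<v_\eps$ at $(t_\eps,x_\eps)$, we have $a=0$, and the inequalities hold with $q=a$.

Finally, $q=a$ cannot occur if $a=0$ and $\inf W>0$. So $q\in\mathcal S$ by Claim~\ref{cl:K}.
\end{proof}

The state $q$ in Claim~\ref{cl:zones} is unique, and it is locally constant on $\{v_\eps>W_\eps\}$. Let $Z_q$ equal $v_\eps-W_\eps$ on the part of this set which is labelled by $q$, and $0$ elsewhere in $D/\eps$. Then $Z_q$ is continuous, takes values in $[0,1]$ and satisfies \eqref{lin}. It vanishes at $t=0$, because the base of $D$ is a compact set disjoint from $F$. Lemma~\ref{lem:cone}, with $T=(t_0+r)/\eps$, gives
\begin{equation}\label{expo}
(v_\eps-W_\eps)(t_1/\eps,x)\le Ce^{-2\omega r/\eps}\,e^{\kappa|x-x_0/\eps|}
\end{equation}
whenever $(t_1,\eps x)\in D$. For the other $x$ we have $|x-x_0/\eps|\ge\rho r/\eps$, where $B_\rho\subset K$. After increasing $C$ and $\kappa$, \eqref{expo} therefore holds on all of $\R^N$. The constants $\omega$, $\kappa$ and $C$ do not depend on $\eta$, $r$ or $\eps$.

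\medskip\noindent\emph{Step 4: conclusion.} We choose $\eta<\omega/C_\kappa$. Since $t_2-t_1\le2\eta r$, \eqref{gauss} and \eqref{expo} yield
$$v_\eps(t_2/\eps,h_\eps+y_*)-W(0,y_*)\le C'e^{2(C_\kappa\eta-\omega)r/\eps}\to0 .$$
On the other hand, $\tau_b(x_0)\le t_0<t_2$, so the first term on the left has lower limit at least $b(y_*)$. This contradicts $W(0,y_*)\le b(y_*)-\delta$. Condition $(T2)$ and Proposition~\ref{prop:hom} are proved.\qed

\subsection{Proof of Theorems~\ref{th:shape} and~\ref{th:hom}}

A datum which touches $p$ does not lie below any $v_\Lambda$. The following lemma deals with this. For $r>0$ let $F_r=\{\dist(\cdot,F)\le r\}$.

\begin{lemma}\label{lem:upper}
There are $\sigma,T>0$, with $3\sigma<\min(p-q)$ for all $q\in\cP\setminus\{p\}$, such that the following holds for all $r,\eta>0$ and all small $\eps$. Let
$$\Lambda=\Z^N\cap(F_{3r}/\eps),\qquad V(t,x)=v_\Lambda(T+(1+\eta)t,x).$$
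If $u(0,\cdot)$ vanishes outside $F_r/\eps$, then $u\le V$ at every point where $p-V\ge2\sigma$.
\end{lemma}

\begin{proof}
Choose $\lambda,\omega>0$ with $\|A\|_\infty\lambda^2+\omega\le\lambda\gamma/\sqrt N$. Take $\sigma$ as in the statement, and so small that $\partial_uf(x,s)\le\partial_uf(x,p)+\omega$ for $p-\sigma\le s\le p$. Let $d(x)=\dist(x,F_r/\eps)$, and let $m$ solve
$$\partial_tm=\cL m+(\partial_uf(x,p)+\omega)m,\qquad m(0,\cdot)=p\,\mathbf 1_{F_r/\eps}.$$
Split the datum among $O(\eps^{-N})$ unit cells, and compare each piece with the exponential solutions for $\xi=\pm\lambda e_i$. Since $k_p(0)\le0$, \eqref{eigen} gives
\begin{equation}\label{mbound}
m(t,x)\le C\eps^{-N}e^{\lambda(\gamma t-d(x))/\sqrt N}.
\end{equation}

For small $\eps$ we have $\dist(x,\Lambda)\le(d(x)-r/\eps)_++\sqrt N$. By \eqref{inv}, if $T$ is large, then $p-V\ge\sigma$ implies $d(x)>\gamma t+r/\eps$. By \eqref{mbound} and local parabolic estimates, $m+|\nabla m|\to0$ uniformly on $\{p-V\ge\sigma\}$ as $\eps\to0$. Moreover, by Lemma~\ref{lem:flat} and the choice of $\sigma$, we can increase $T$ and find $\nu>0$, both independent of $\Lambda$, such that $\partial_tv_\Lambda\ge\nu$ whenever $t\ge T$ and $\sigma\le p-v_\Lambda\le2\sigma$.

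Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\sigma]$ and to $0$ on $[2\sigma,+\infty)$. Set $\bar u=V+\chi(p-V)\,m$, and consider $\partial_t\bar u-\cL\bar u-f(x,\bar u)$ on the set $\{\bar u\le p\}$. Where $p-V<\sigma$, it is nonnegative by the choice of $\sigma$. Where $p-V>2\sigma$, it equals $\eta\,\partial_tv_\Lambda\ge0$. In between, it is at least $\eta\nu-C(m+|\nabla m|)$, which is positive for small $\eps$. So $\min\{p,\bar u\}$ is a supersolution. It equals $p$ on $F_r/\eps$ at $t=0$, hence it dominates $u$.
\end{proof}

Consider now solutions $u_\eps$ with the two following properties. First, for each $r>0$, $u_\eps(0,\cdot)$ vanishes outside $F_r/\eps$ when $\eps$ is small. Second, $u_\eps(s,\cdot)\ge v_{\Lambda_\eps}(0,\cdot)$ for a fixed $s\ge0$ and some sets with $\eps\Lambda_\eps\to F$. We claim that \eqref{conv} holds.

The lower bound follows from Proposition~\ref{prop:hom}. For the upper bound, let $(t,x)$ lie off the graphs of the arrival times, with $q=Q_F(t,x)\neq p$. By $(T0)$ and Proposition~\ref{prop:comp}$(i)$, $Q_{F_{3r}}\le Q_F(\cdot+3Cr,\cdot)$. Hence $Q_{F_{3r}}((1+\eta)t,x)\le q$ for small $r$ and $\eta$. By \eqref{local}, $V\le q+o(1)$ along any sequence of points whose rescalings tend to $(t,x)$. There $p-V\ge2\sigma$, so $u_\eps\le q+o(1)$ by Lemma~\ref{lem:upper}. The claim follows.

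Theorem~\ref{th:hom}$(ii)$ is the case $s=0$ and $\Lambda_\eps=\{h:\ h+\operatorname{supp}\theta\subset\Omega/\eps\}$. An invading solution $u$ corresponds to $u_\eps=u$, $\Lambda_\eps=F=\{0\}$ and $s$ large. For each $\lambda>0$, the map $Q_{\{0\}}(\lambda t,\lambda x)$ is again a terrace flow issued from $\{0\}$. By uniqueness, the arrival times of $Q_{\{0\}}$ are positively homogeneous, and so $\partial\Sigma_q=\{\tau_q=1\}$. Theorem~\ref{th:shape}, with $q_y=Q_{\{0\}}(1,y)$, now follows from \eqref{conv} at $t=1$, together with \eqref{finite} for large $|y|$. This also proves Theorem~\ref{th:hom}$(i)$.\qed

\section{The recursive Freidlin--G\"artner formula}\label{sec:formula}

We prove Theorem~\ref{th:formula}. Let $Q=Q_{\{0\}}$, and denote by $G_k$ the right-hand side of \eqref{formula}.

We first show that $\Sigma_{p_k}\subset G_k$. Fix $e$ and write $S_j$ for $S_j(e)$, so that $0=S_{-1}<S_0\le\dots\le S_{M-1}$. Let $j$ be an index with $S_j>S_{j-1}$, and let $l$ be the largest index with $S_l=S_j$. Take $x_0\in\Sigma_{p_j}$ with $x_0\cdot e=S_j$. It belongs to no higher shape, so $Q(1,x_0)=p_j$. For $a=p_{l+1}$, homogeneity gives
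$$\tau^a(x)=\tau_{p_l}(x)\ge x\cdot e/S_j\qquad\text{for all }x,$$
and both sides equal $1$ at $x_0$. By $(T2)$, $c_{p_j,p_{l+1}}(e)\ge S_j$.

If $S_k>S_{k-1}$, we apply this with $j=k$, then with $j=l+1$, and so on until $p_M=0$ is reached. By \eqref{chain}, $c_{p_k,0}(e)\ge S_k$. In all cases $S_k\le\max\{c_{p_k,0}(e),S_{k-1}\}$, as required.

We prove the opposite inclusion by induction on $k$. Let $\tau=\tau_{p_k}$, and let $x\ne0$ be a point where $\tau$ is differentiable. By homogeneity $\nabla\tau(x)\ne0$; let $e$ be its direction. Some $C^1$ function touches $\tau$ from above at $x$, so $(T1)$ with $a=0$ gives
$$|\nabla\tau(x)|\,c_{p_k,0}(e)\le1 .$$
If $k\ge1$, then $\Sigma_{p_{k-1}}=G_{k-1}$ is convex, so $\tau_{p_{k-1}}$ is subadditive. For $y\in\Sigma_{p_{k-1}}$ and $s>0$, Proposition~\ref{prop:comp}$(ii)$ thus applies to $Q'=Q(\cdot+s,\cdot+sy)$ with $\bar q=p_{k-1}$. It gives $\tau(x+sy)\le\tau(x)+s$. Letting $s\to0$ and maximizing over $y$, we get
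$$|\nabla\tau(x)|\,S_{k-1}(e)\le1,$$
which is trivially true for $k=0$ as well. Hence each $z\in G_k$ satisfies $z\cdot\nabla\tau\le1$ almost everywhere. As $\tau$ is Lipschitz, $\tau(z)\le\tau(0)+1=1$, that is, $z\in\Sigma_{p_k}$.\qed

\section{Two examples}\label{sec:ex}

We now prove Theorem~\ref{th:ex}. In both examples the diffusion operator is the Laplacian.

\subsection{A tristable case in dimension two}

We borrow from Ding and Giletti~\cite{DG} the idea of perturbing a balanced reaction away from the graphs of some of its fronts. Let
$$g_s(u)=u(1-u)(u-\tfrac12+s),\qquad U(z)=\big(1+e^{z/\sqrt2}\big)^{-1}.$$
Then $U(x\cdot e-\sqrt2\,st)$ is a front for the reaction $g_s$. Let $\chi(x,u)\ge0$ be smooth, $\Z^2$-periodic in $x$, and positive at $x=(\frac12,\frac12)$, $u=\frac32$. We take its support, modulo $\Z^2$, in so small a neighbourhood of this point that
\begin{equation}\label{avoid}
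\chi\big(x,1+U(\pm x_i-z)\big)\equiv0\qquad\text{for } i=1,2\ \text{ and }\ \dist(z,\Z)\le\tfrac14 .
\end{equation}
For small $\sigma>0$ and $s\ge0$, define a $C^1$ function by
$$f(x,u)=\begin{cases}\lambda\,g_{10s}(u),&u\le1,\\ g_s(u-1)+\sigma\chi(x,u),&u\ge1,\end{cases}\qquad\lambda=\frac{1-2s}{1+20s}.$$

When $\sigma=s=0$, we have $\partial_uf\le1/4<4\pi^2$. Poincar\'e's inequality, applied to the derivatives of a state, shows that it is constant. By compactness, for small $\sigma$ and $s$, every state is close to one of $0,\frac12,1,\frac32,2$. By the sign of $\partial_uf$ near these values, it is either one of the linearly stable constants $0,1,2$, or it is linearly unstable. We fix such a $\sigma$ and a small $\delta$, both independent of $s$.

For $s>0$, the reaction lies above the homogeneous one $f_{\rm hom}$ obtained with $\sigma=0$. The latter is positive just below $2$ and satisfies $\int_u^2f_{\rm hom}>0$ for all $u\in[0,2)$, which ensures the existence of invading solutions~\cite{DP}. So Assumption~\ref{ass} holds, and we may take $\cP=\{0,1,2\}$.

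\medskip\noindent\emph{The spreading shape.} By the stability of bistable fronts~\cite{FM}, $c_{1,0}(e)=c_*:=10\sqrt{2\lambda}\,s$ for all $e$. Let $z(t)$ start from a large integer, increase with speed $\sqrt2\,s$ while $\dist(z,\Z)\le\frac14$, and jump forward over the remaining intervals. By \eqref{avoid}, the functions $1+U(\pm x_i-z(t))$ solve the equation between jumps, and they jump upwards. They are thus supersolutions, and $c_{2,0}(\pm e_i)\le2\sqrt2\,s$. By Theorem~\ref{th:formula}, $\Sigma_2\subset\overline B_{4s}$. Since $4s<c_*$, the same theorem gives
$$\Sigma_1=\overline B_{c_*}.$$

\noindent\emph{The planar speeds.} Fix a direction $e_*$ with irrational slope.

\begin{claim}\label{cl:fast}
For small $s>0$, we have $c_{2,0}(e)\ge2c_*$ whenever $|e-e_*|\le s$.
\end{claim}

Since $\bar c\ge\max\{c_*,c_{2,0}\}$, the claim shows that $\mathcal W(\bar c)$ contains $\overline B_{c_*}$ and also $(1+\eta)c_*e_*$ for some $\eta>0$. This proves Theorem~\ref{th:ex}$(i)$.

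\begin{proof}[Proof of Claim~\ref{cl:fast}]
If the claim fails along a sequence $s\to0$, we apply Lemma~\ref{lem:barrier}$(ii)$ with $c=2c_*$ and pass to the limit. We obtain a solution $W$ of the equation with $s=0$, defined for $t\le0$, such that $W\ge2-\delta$ for $x\cdot e_*\le-4$, and $W\not\equiv2$. We show, for $j=0$ and then for $j=1$, that $W\ge j$ implies $W\ge j+1$. This will be a contradiction.

Write $U_z=j+U(x\cdot e_*-z)$. By~\cite{FM}, there are $C_0,\mu>0$ such that, for $0<d\le\delta$, the maximum of $j$ and $U_{z-C_0d(1-e^{-\mu t})}-de^{-\mu t}$ is a subsolution. Starting it at times which tend to $-\infty$, we get
\begin{equation}\label{slide}
W\ge U_z-d\ \text{ for all }t\le0\quad\Longrightarrow\quad W\ge U_{z-C_0d}\ \text{ for all }t\le0 .
\end{equation}
The left-hand side holds for $d=\delta$ and $z$ very negative. So $z^*=\sup\{z:\ W\ge U_z\}>-\infty$, and we must show that $z^*=+\infty$. Suppose that it is finite.

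For each $R$, the function $W-U_{z^*}$ has a positive infimum on $\{t\le0,\ |x\cdot e_*-z^*|\le R\}$. Otherwise a limit of translates of $W$, by vectors $(t_n,h_n)$ with $h_n\in\Z^2$ and $h_n\cdot e_*$ bounded, would touch some subsolution $U_z$ from above. It would then coincide with $U_z$ at earlier times. For $j=0$ this is impossible, since the limit is at least $2-\delta$ on a half-plane. For $j=1$ it forces $\chi(x,U_z(x))\equiv0$. This is also impossible, since $U_z=\frac32$ on the line $x\cdot e_*=z$, which is dense modulo $\Z^2$.

Choose $R$ such that $|U'(y)|\le1/(2C_0)$ for $|y|\ge R-1$. For small $\rho>0$ we then have $W\ge U_{z^*+\rho}-\rho/(2C_0)$. By \eqref{slide}, $W\ge U_{z^*+\rho/2}$, contrary to the definition of $z^*$.
\end{proof}

\subsection{A nonconvex invaded set in dimension three}

We use a large period $\ell$, which can be brought back to $1$ by scaling. Let $\mathcal G$ consist of the lines parallel to $e_1$ through the points $(0,j\ell,k\ell)$, and the lines parallel to $e_2$ through the points $(j\ell,0,(k+\frac12)\ell)$, where $j,k\in\Z$. Let $\chi(x)\in[0,1]$ be smooth and $\ell\Z^3$-periodic, equal to $1$ within distance $\frac12$ of these lines and to $0$ beyond distance $1$.

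Let $f_0$ be a $C^1$ bistable reaction on $[0,1]$ with positive integral, $f_0'(1)<0$, and $f_0(u)=-u$ on $[0,2\alpha]$ for some $\alpha>0$. We extend it to $\R$ with $|f_0'|\le L$. Let $g\ge0$ be smooth and positive exactly on $(\alpha/2,\alpha)$. We take
$$f(x,u)=f_0(u)+M\chi(x)g(u),\qquad p=1,$$
with $M$ large. The states $0$ and $1$ are linearly stable. As $f\ge f_0$, there is an invading solution $u$ by~\cite{AW}. Let $\Sigma=\bigcup_{q\ne0}\Sigma_q$. A low front will run quickly along each line, without being able to ignite the other lines.

\medskip\noindent\emph{Slow propagation along the diagonal.} For $\Gamma\in\mathcal G$, let $\rho_\Gamma=\alpha\min\{1,e^{1-\dist(\cdot,\Gamma)}\}$. It satisfies $\Delta\rho_\Gamma\le\rho_\Gamma$ weakly. We fix $\ell$ so large that, at every point, the sum of the $\rho_\Gamma$ over all lines but a nearest one is at most $\alpha/4$. Let $\Psi=C_0e^{(1+L)t-|x|}$, with $C_0$ such that $\Psi(0,\cdot)\ge u(0,\cdot)$. Then $\partial_t\Psi-\Delta\Psi\ge L\Psi$.

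Call $\Gamma$ \emph{active} at time $t$ if $\Psi(t,\cdot)>\alpha/4$ somewhere within distance $1$ of $\Gamma$. Let $\rho$ be the sum of the $\rho_\Gamma$ over the active lines, and let $\bar u=\Psi+\rho$. Within distance $1$ of an active line, $\bar u\ge\alpha$. Within distance $1$ of any other line, $\bar u\le\alpha/2$. Hence $\chi\,g(\bar u)\equiv0$. Since $\rho\le2\alpha$ and $\rho$ is nondecreasing in time,
$$f(x,\bar u)\le f_0(\rho)+L\Psi=-\rho+L\Psi\le\partial_t\bar u-\Delta\bar u .$$
Thus $u\le\bar u$. There are $O(t^2)$ active lines, and they pass within $(1+L)t+O(1)$ of the origin. So $u(t,ty)\to0$ whenever $y_1,y_2>1+L$. Each $\Sigma_q$ is the closure of its interior, and Theorem~\ref{th:shape} gives
\begin{equation}\label{quadrant}
\Sigma\cap\{y_1>1+L,\ y_2>1+L\}=\emptyset\qquad\text{for every }M.
\end{equation}

\noindent\emph{Fast propagation along the axes.} By~\cite{AW}, there is a continuous, compactly supported datum $0\le\zeta<\alpha$ from which the solution of $\partial_tw=\Delta w+g(w)$ converges locally uniformly to $\alpha$. By continuous dependence there are $T,R,\sigma>0$ such that the solution of
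$$\partial_tw=\Delta w+g(w)-\sigma w\ \text{ in }B_R,\qquad w=0\ \text{ on }\partial B_R,\qquad w(0,\cdot)=\zeta,$$
extended by zero, satisfies $w(T,\cdot)\ge\zeta(\cdot-e_i)$ for $i=1,2$. If $\sqrt M\ge2R$ and $\sigma M\ge L$, then $w(Mt,\sqrt M(x-x_0))$ is a subsolution of \eqref{E} for every point $x_0$ on a line of $\mathcal G$.

Fix $x_0$ on a line parallel to $e_i$. At some time $t_0$ we have $u(t_0,\cdot)\ge\zeta(\sqrt M(\cdot-x_0))$. By induction,
$$u(t_0+nT/M,x)\ge\zeta\big(\sqrt M(x-x_0)-ne_i\big)\qquad\text{for all }n\ge0 .$$
As $\Sigma$ is closed, Theorem~\ref{th:shape} shows that it contains $(\sqrt M/T)e_1$ and $(\sqrt M/T)e_2$. By \eqref{quadrant}, it does not contain their midpoint when $\sqrt M>2T(1+L)$. This proves Theorem~\ref{th:ex}$(ii)$.\qed

\begin{thebibliography}{99}

\bibitem{AG} M. Alfaro and T. Giletti, Asymptotic analysis of a monostable equation in periodic media, \emph{Tamkang J. Math.} 47 (2016), 1--26.

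\bibitem{Ar} D. G. Aronson, Bounds for the fundamental solution of a parabolic equation, \emph{Bull. Amer. Math. Soc.} 73 (1967), 890--896.

\bibitem{AW} D. G. Aronson and H. F. Weinberger, Multidimensional nonlinear diffusion arising in population genetics, \emph{Adv. Math.} 30 (1978), 33--76.

\bibitem{BS} G. Barles and P. E. Souganidis, A new approach to front propagation problems: theory and applications, \emph{Arch. Ration. Mech. Anal.} 141 (1998), 237--296.

\bibitem{BHN} H. Berestycki, F. Hamel and G. Nadin, Asymptotic spreading in heterogeneous diffusive excitable media, \emph{J. Funct. Anal.} 255 (2008), 2146--2189.

\bibitem{CL} M. G. Crandall and P.-L. Lions, Viscosity solutions of Hamilton--Jacobi equations, \emph{Trans. Amer. Math. Soc.} 277 (1983), 1--42.

\bibitem{DG} W. Ding and T. Giletti, Admissible speeds in spatially periodic bistable reaction-diffusion equations, \emph{Adv. Math.} 389 (2021), 107889.

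\bibitem{DM} Y. Du and H. Matano, Radial terrace solutions and propagation profile of multistable reaction-diffusion equations over $\R^N$, arXiv:1711.00952.

\bibitem{DP} Y. Du and P. Pol\'a\v cik, Locally uniform convergence to an equilibrium for nonlinear parabolic equations on $\R^N$, \emph{Indiana Univ. Math. J.} 64 (2015), 787--824.

\bibitem{DGM} A. Ducrot, T. Giletti and H. Matano, Existence and convergence to a propagating terrace in one-dimensional reaction-diffusion equations, \emph{Trans. Amer. Math. Soc.} 366 (2014), 5541--5566.

\bibitem{FM} P. C. Fife and J. B. McLeod, The approach of solutions of nonlinear diffusion equations to travelling front solutions, \emph{Arch. Ration. Mech. Anal.} 65 (1977), 335--361.

\bibitem{FG} J. G\"artner and M. I. Freidlin, On the propagation of concentration waves in periodic and random media, \emph{Soviet Math. Dokl.} 20 (1979), 1282--1286.

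\bibitem{GM} T. Giletti and H. Matano, Existence and uniqueness of propagating terraces, \emph{Commun. Contemp. Math.} 22 (2020), 1950055; arXiv:1906.01390.

\bibitem{GR1} T. Giletti and L. Rossi, Pulsating solutions for multidimensional bistable and multistable equations, \emph{Math. Ann.} 378 (2020), 1555--1611.

\bibitem{GR2} T. Giletti and L. Rossi, Stability of propagating terraces in spatially periodic multistable equations in $\R^N$, arXiv:2503.07128.

\bibitem{GHR} H. Guo, F. Hamel and L. Rossi, Reaction-diffusion equations in periodic media: spreading speeds and spreading sets, arXiv:2609.18795.

\bibitem{LZ} J. Lin and A. Zlato\v s, Stochastic homogenization for reaction-diffusion equations, \emph{Arch. Ration. Mech. Anal.} 232 (2019), 813--871.

\bibitem{MS} A. J. Majda and P. E. Souganidis, Large scale front dynamics for turbulent reaction-diffusion equations with separated velocity scales, \emph{Nonlinearity} 7 (1994), 1--30.

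\bibitem{R} L. Rossi, The Freidlin--G\"artner formula for general reaction terms, \emph{Adv. Math.} 317 (2017), 267--298.

\bibitem{W} H. F. Weinberger, On spreading speeds and traveling waves for growth and migration models in a periodic habitat, \emph{J. Math. Biol.} 45 (2002), 511--548.

\end{thebibliography}

\end{document}
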